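\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{example}[theo]{Example}

\def\G{\Gamma}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\T{{\cal T}}
\def\one{{\bf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{A Converse of Eigenvalue Interlacing:\\
Ramanujan Graphs with a Prescribed Quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eigenvalue interlacing bounds the parameters of a graph by looking only at the
quotient matrix of a vertex partition. Here we prove a converse. Let $B$ be the
quotient matrix of a regular (equitable) partition of a connected graph, and let
$\rho_B$ be the spectral radius of the tree that covers all such graphs. We show
that there are arbitrarily large simple graphs with quotient matrix $B$ in which
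every eigenvalue not inherited from $B$ is at most $\rho_B$. If loops and multiple
edges are allowed, the cells may have any sizes compatible with $B$. The bound is
best possible, and it proves a conjecture of Mohar. As a consequence, we determine
which trees cover a Ramanujan graph. The theorem also shows that several classical
spectral bounds are sharp, even for Ramanujan graphs. For instance, for every
$d\ge 3$ there are infinitely many $d$-regular bipartite Ramanujan graphs whose
order $n$ and diameter $D$ satisfy
$$
2\log_{d-1}n-5<D<2\log_{d-1}n+2,
$$
where the upper bound holds for all such graphs. Similar results are obtained for
the $k$-independence number, the distance between two subsets, and the vertex
expansion of small sets.
\end{abstract}

\section{Introduction}

Many spectral bounds for graph parameters are proved in the same way. The object
under study (an independent set, two distant subsets, a set with few neighbours)
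gives a partition of the vertices. The partition gives a small quotient matrix,
whose eigenvalues interlace those of the graph. Haemers' survey \cite{ha95} is the
standard account of the method, and Fiol \cite{f99} developed it for non-regular
graphs and for distance parameters. Such a proof forgets everything about the graph
except the quotient, and one wants to know whether anything has been lost. We first
fix the language in which this question has a precise answer.

A {\it graph} is finite and simple, whereas a {\it multigraph} may have loops and
parallel edges. The adjacency matrix $A=A(\G)$ of a multigraph $\G$ with vertex set
$V$ counts the edges between two vertices, each loop being counted twice. Its
eigenvalues are $\lambda_1\ge\lambda_2\ge\cdots$. We write $\partial$ for the
distance between vertices or subsets, and $\alpha_k$ for the {\it $k$-independence
number}, the largest number of vertices at mutual distance greater than $k$. A
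connected graph is {\it Ramanujan} if all its eigenvalues other than $\pm\lambda_1$
are bounded in absolute value by the spectral radius of its universal cover
\cite{gr95,ln98}. For a $d$-regular graph this radius is $2\sqrt{d-1}$.

A partition $V=V_1\cup\cdots\cup V_m$ is {\it regular}, with {\it quotient matrix}
$B=(b_{ij})$, if $\sum_{v\in V_j}(A)_{uv}=b_{ij}$ for all $u\in V_i$. The sizes
$n_i=|V_i|$ then satisfy
\begin{equation}\label{sizes}
n_ib_{ij}=n_jb_{ji},\qquad n_ib_{ii}\ \mbox{is even}\qquad(1\le i,j\le m).
\end{equation}
A {\it degree matrix} is an irreducible matrix $B$ of non-negative integers for
which (\ref{sizes}) has a solution in positive integers, and such a solution is an
{\it admissible size vector}. (Every $1\times1$ matrix counts as irreducible.) The
eigenvalues of $B$ are eigenvalues of $A$. The remaining eigenvalues of $A$ will be
called {\it new}. Up to isomorphism, there is a unique tree $\T_B$ whose vertices
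have types $1,\ldots,m$ and in which each vertex of type $i$ has $b_{ij}$ neighbours
of type $j$. It is the universal cover of every connected multigraph with quotient
$B$. We denote by $\rho_B$ the norm of its adjacency operator on $\ell^2$.

Two restrictions on a large connected graph with quotient $B$ are known. It inherits
the eigenvalues of $B$. Moreover, by the Alon--Boppana theorem in the form given by
Greenberg \cite{gr95} and Mohar \cite{mo10}, its largest new eigenvalue is at least
$\rho_B-o(1)$. Our main result is that nothing else is forced at the top of the
spectrum: {\it for every degree matrix $B$, there are arbitrarily large graphs with
quotient $B$ whose new eigenvalues are all at most $\rho_B$} (Theorems \ref{main}
and \ref{simple}). This proves a conjecture of Mohar \cite{mo10}.

The closest earlier results come from the interlacing families of Marcus, Spielman
and Srivastava. If $B$ is itself the adjacency matrix of a graph, the statement
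follows from their theorem on $2$-lifts \cite{mss1}, which Hall, Puder and Sawin
\cite{hps} extended to lifts of any order. Regular bipartite multigraphs of all sizes
were obtained in \cite{mss4}, and biregular ones by Gribinski and Marcus \cite{gm}.
When the cells have unequal sizes, however, $B$ is not a graph that can be lifted.
Nor does it help to lift an arbitrary graph with quotient $B$, because its unwanted
eigenvalues survive in all its lifts. We work instead with a random pairing of
half-edges. The main step is a change of basis that turns the expected characteristic
polynomial of the new eigenvalues into an average of matching polynomials of smaller
graphs, which do not have quotient $B$ but are still dominated by $\T_B$.

As in \cite{mss1,mss4,hps}, only the largest new eigenvalue is controlled. This gives
a two-sided bound in the bipartite case, and nothing is claimed about the least
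eigenvalue otherwise. The tools are collected in the next two sections, and the
theorem is proved in Section 4. The remaining sections apply it to covering trees,
to distance parameters, and to vertex expansion.

\section{Regular Partitions and Covering Trees}

Let $\G$ be a multigraph with a regular partition whose quotient is the degree matrix
$B$. The vectors that are constant on each cell form an invariant subspace of $A$, on
which $A$ acts as $B$. Its orthogonal complement is
$$
U=U_1\oplus\cdots\oplus U_m,\qquad
U_i=\Big\{f\in\R^{V_i}:\ \sum_{v\in V_i}f_v=0\Big\},
$$
and the new eigenvalues are those of $A$ on $U$. By (\ref{sizes}), $B$ is similar to
the symmetric matrix with entries $\sqrt{b_{ij}b_{ji}}$. (For connected $\G$, this
is the weight-quotient matrix of \cite{f99}.) We say that $B$ is {\it bipartite} if
its indices can be split into two classes so that $b_{ij}=0$ whenever $i$ and $j$ are
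in the same class.

\begin{lema}\label{basic}
Let $\G$ and $B$ be as above.
\begin{itemize}
\item[(a)] If $B$ is bipartite, then $\G$ is bipartite and its new eigenvalues are
symmetric about $0$.
\item[(b)] If all the new eigenvalues are smaller than $\lambda_1(B)$, then $\G$ is
connected.
\item[(c)] If $\G_0$ is a connected sub-multigraph of $\G$, then $B_0=A(\G_0)$ is a
degree matrix and $\rho_{B_0}\le\rho_B$.
\end{itemize}
\end{lema}

\begin{proof}
(a) Changing the signs on the cells of one class preserves $U$ and conjugates $A$
to $-A$.

(b) The positive eigenvector of $B$ gives a positive eigenvector of $A$, so every
component of $\G$ has the eigenvalue $\lambda_1(B)$. This eigenvalue is simple for
$B$ and is not new. Hence there is only one component.

(c) The matrix $B_0$ is symmetric, irreducible, and has even diagonal. The type of a
vertex of $\T_{B_0}$ is a vertex of $\G$; replace it by the index of its cell. Then a
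vertex of type $j$ has at most $b_{jk}$ neighbours of type $k$. Therefore $\T_{B_0}$
can be embedded in $\T_B$, level by level from a root.
\end{proof}

The number $\rho_B$ enters our argument only through the next lemma, which is a form
of the bound of Heilmann and Lieb \cite{hl} and Godsil \cite{go81} for the roots of
the matching polynomial. Given a loopless multigraph $\Delta$ and numbers
$\delta_v\ge0$ on its vertices, put
$$
\mu_\Delta(x)=\sum_{{\cal M}}(-1)^{|{\cal M}|}
\prod_{v\ {\rm not\ covered\ by}\ {\cal M}}(x+\delta_v),
$$
where ${\cal M}$ runs over the matchings of $\Delta$, parallel edges being
distinguished.

\begin{lema}\label{matching}
Let $B$ be a degree matrix. Suppose that the vertices of $\Delta$ have types
$1,\ldots,m$, and that each vertex of type $j$ sends at most $b_{jk}$ edges to
vertices of type $k$. Then $\mu_\Delta(x)>0$ for all $x>\rho_B$.
\end{lema}

\begin{proof}
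Fix $x>\rho_B$. If $b_{ij}>0$, take adjacent vertices $u,v$ of $\T_B$ of types $i,j$,
and let $\T_{ij}$ be the component of $\T_B-u$ that contains $v$. Its adjacency
operator has norm at most $\rho_B$, so
$$
g_{ij}=\big((xI-A(\T_{ij}))^{-1}\big)_{vv}
$$
is well defined and positive. Put $g_{ij}=0$ if $b_{ij}=0$. Taking the Schur
complement at $v$, first in $\T_B$ and then in $\T_{ij}$, we get
\begin{equation}\label{green}
x-\sum_kb_{jk}g_{jk}>0,\qquad
x-\sum_kb_{jk}g_{jk}+g_{ji}=\frac1{g_{ij}}\quad(b_{ij}>0).
\end{equation}

We prove two statements together, by induction on the order of $\Delta$. The first is
that $\mu_\Delta(x)>0$. The second is that, if a vertex $v$ of type $j$ sends at most
$b_{ji}-1$ edges to vertices of type $i$, then
$\mu_{\Delta-v}(x)/\mu_\Delta(x)\le g_{ij}$. With no vertices we have $\mu_\Delta=1$.
Otherwise, let $v$ be any vertex, of type $j$, and let $d_k\le b_{jk}$ be the number
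of edges from $v$ to vertices of type $k$. A neighbour $w$ of $v$ of type $k$ sends,
in $\Delta-v$, at most $b_{kj}-1$ edges to vertices of type $j$. Splitting the
matchings according to the edge at $v$, and using the induction hypothesis, we obtain
$$
\frac{\mu_\Delta(x)}{\mu_{\Delta-v}(x)}
=x+\delta_v-\sum_{{\rm edges}\ vw}\frac{\mu_{\Delta-v-w}(x)}{\mu_{\Delta-v}(x)}
\ge x-\sum_kd_kg_{jk}.
$$
By (\ref{green}), the right-hand side is positive, and it is at least $1/g_{ij}$ when
$d_i\le b_{ji}-1$.
\end{proof}

\section{Expected characteristic polynomials}

We need two facts about averages of characteristic polynomials over a finite group.
The first is the argument with random swaps of Marcus, Spielman and Srivastava
\cite{mss4} (see also \cite{hps}). We include a proof because our matrices are
compressed by an arbitrary rectangular matrix $L$.

\begin{lema}\label{swaps}
Let $G$ be a group of $h\times h$ permutation matrices generated by transpositions.
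Let $M$ be a real symmetric $h\times h$ matrix, and $L$ a real $h\times N$ matrix,
$N\ge1$. Then the polynomial
$$
p(x)=\E_{g\in G}\det(xI-L^\top gMg^\top L)
$$
has only real roots. Moreover, for some $g\in G$, the largest eigenvalue of
$L^\top gMg^\top L$ is at most the largest root of $p$.
\end{lema}

\begin{proof}
Consider maps $X\mapsto F_X$ from real symmetric $h\times h$ matrices to monic real
polynomials of degree $N$. Call such a map {\it good} if, for every $X$,
\begin{itemize}
\item[(i)] $F_X$ has only real roots;
\item[(ii)] for every $u\in\R^h$ there is a polynomial $K$, either zero or of degree
$N-1$ with positive leading coefficient, such that $F_{X+suu^\top}=F_X-sK$ for all
$s\in\R$.
\end{itemize}
The map $F^{(0)}_X=\det(xI-L^\top XL)$ is good, by the formula for the determinant
of a rank-one update.

Let $F$ be good, let $S$ be a transposition, and put $F'_X=\frac12(F_X+F_{SXS})$. We
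claim that $F'$ is good, and that at least one of $F_X$ and $F_{SXS}$ has no root
greater than the largest root of $F'_X$.

Property (ii) for $F'$ is immediate. Write $S=I-2ww^\top$ with $\|w\|=1$. Then
$SXS-X=wy^\top+yw^\top$ for some vector $y$, and so $SXS-X=uu^\top-vv^\top$ for some
vectors $u,v$. With $Y=X-vv^\top$, we have $X=Y+vv^\top$ and $SXS=Y+uu^\top$. Hence
$$
F_X=F_Y(1-R_1),\qquad F_{SXS}=F_Y(1-R_2),
$$
where $R_\ell=K_\ell/F_Y$ and $K_1,K_2$ are given by (ii) at $Y$.

Suppose that $K_\ell\ne0$. Since $F_Y-sK_\ell$ has only real roots for all real $s$,
the function $R_\ell$ takes no non-zero real value on the open upper half-plane. Being
an open map, it does not take the value $0$ there either. At infinity it behaves as
$c/x$ with $c>0$, so its imaginary part is negative on the whole upper half-plane.
This forces its poles, which are real, to be simple with positive residues. Thus, in
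all cases, $R_1$, $R_2$ and $R=\frac12(R_1+R_2)$ have the form
$$
\sum_j\frac{c_j}{x-r_j},\qquad c_j\ge0,
$$
where the $r_j$ are the distinct roots of $F_Y$. In particular, $1-R$ has no non-real
zero, and $F'_X=F_Y(1-R)$ satisfies (i).

Let $r$ and $\theta$ be the largest roots of $F_Y$ and $F'_X$, respectively. If $r$ is
a pole of $R$, then $1-R$ vanishes somewhere in $(r,\infty)$. If it is not, then
$F'_X(r)=0$. So $\theta\ge r$, and $R<1$ on $(\theta,\infty)$. Suppose that both $F_X$
and $F_{SXS}$ had a root greater than $\theta$, and let $x_0$ be the smaller of these
two roots. As $R_1$ and $R_2$ are non-increasing on $(r,\infty)$, we would get
$R_1(x_0)\ge1$ and $R_2(x_0)\ge1$, contradicting $R(x_0)<1$. The claim is proved.

Now let $S_1,S_2,\ldots$ run cyclically through a set of transpositions generating
$G$, and define $F^{(k)}_X=\frac12\big(F^{(k-1)}_X+F^{(k-1)}_{S_kXS_k}\big)$. Then
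$$
F^{(k)}_M=\E\det(xI-L^\top gMg^\top L),\qquad
g=S_1^{\epsilon_1}\cdots S_k^{\epsilon_k},
$$
where the $\epsilon_i\in\{0,1\}$ are independent and uniform. By the claim, this
polynomial has only real roots. Choosing $\epsilon_k,\ldots,\epsilon_1$ in turn, we
also find a $g\in G$ for which the largest eigenvalue of $L^\top gMg^\top L$ is at
most the largest root of $F^{(k)}_M$. One full cycle produces the identity and each
generator with positive probability, so the distribution of $g$ tends to the uniform
one. Hence $F^{(k)}_M\to p$, and the lemma follows from the continuity of the roots
and the finiteness of $G$.
\end{proof}

The second fact is the quadrature principle of \cite{mss4}, in the form involving
exterior powers that is due to Hall, Puder and Sawin \cite{hps}. Say that a finite
group acting orthogonally on a Euclidean space $W$ is {\it ample} if the exterior
powers $\Lambda^kW$, $0\le k\le\dim W$, are absolutely irreducible and pairwise
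non-isomorphic. We use two examples.
\begin{itemize}
\item The symmetric group on $h$ points is ample on the vectors of $\R^h$ with zero
sum. Indeed, the exterior powers are the irreducible representations given by the hook
partitions $(h-k,1^k)$; see \cite[Sections 3.2 and 4.1]{fh}.
\item The group of signed permutations of any orthonormal basis of $W$ is ample.
Indeed, the sign changes act by distinct characters on the exterior products of
distinct sets of basis vectors, and the permutations act transitively on the sets of
each size.
\end{itemize}

\begin{lema}\label{quadrature}
Let $W=W_1\oplus\cdots\oplus W_s$ be an orthogonal decomposition, and let
$G=G_1\times\cdots\times G_s$, where $G_a$ is ample on $W_a$. Let $M$ be a symmetric
operator on $W$, and $L:\R^N\to W$ a linear map. Then
$\E_{g\in G}\det(xI-L^\top gMg^\top L)$ does not depend on the choice of the ample
groups. It is also unchanged if $M$ is conjugated by an orthogonal map preserving
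every $W_a$.
\end{lema}

\begin{proof}
For every operator $Y$ on $W$ we have
$$
\det(xI-L^\top YL)=\sum_{k=0}^N(-1)^kx^{N-k}
\tr\big(\Lambda^k(Y)\,\Lambda^k(LL^\top)\big).
$$
So it is enough to consider the average of $\Lambda^k(gMg^\top)$. The space
$\Lambda^kW$ is the orthogonal sum of the spaces
$\Lambda^{\kappa_1}W_1\otimes\cdots\otimes\Lambda^{\kappa_s}W_s$ with
$\kappa_1+\cdots+\kappa_s=k$. These are absolutely irreducible and pairwise
non-isomorphic representations of $G$. If $\Pi_\kappa$ denote the corresponding
orthogonal projections, Schur's lemma gives
$$
\E_{g\in G}\,\Lambda^k(gMg^\top)=
\sum_\kappa\frac{\tr\big(\Pi_\kappa\Lambda^k(M)\big)}{\tr\Pi_\kappa}\,\Pi_\kappa .
$$
The right-hand side does not involve $G$. Moreover, an orthogonal map preserving every
$W_a$ induces a map that commutes with every $\Pi_\kappa$, so conjugation by it does
not change the traces.
\end{proof}

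\section{Graphs with a prescribed quotient}

We can now prove the main result. We first allow loops and parallel edges, in which
case the sizes of the cells are subject only to the necessary conditions
(\ref{sizes}).

\begin{theo}\label{main}
Let $B$ be a degree matrix and $(n_1,\ldots,n_m)$ an admissible size vector. Then
there is a multigraph with a regular partition into cells of sizes $n_1,\ldots,n_m$,
with quotient matrix $B$, whose new eigenvalues are all at most $\rho_B$.
\end{theo}

\begin{proof}
Take disjoint sets $V_i$ of sizes $n_i$, with union $V$. Whenever $b_{ij}>0$, attach
to each vertex of $V_i$ a set of $b_{ij}$ {\it half-edges} pointing to $V_j$. Let
$H_{ij}$ be the set of these $n_ib_{ij}$ half-edges, and $H$ the disjoint union of all
the $H_{ij}$. Let $Z:\R^V\to\R^H$ be the map that copies the value of each vertex to
its half-edges.

By (\ref{sizes}), there is an involution of $H$ without fixed points that maps each
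$H_{ij}$ onto $H_{ji}$. Let $M$ be its permutation matrix, and let
$G=\prod\Sym(H_{ij})$. For each $g\in G$, the matrix $gMg^\top$ is another such
involution. Joining the paired half-edges, we obtain a multigraph with quotient $B$
and adjacency matrix $Z^\top gMg^\top Z$.

If all $n_i=1$ there are no new eigenvalues, so assume otherwise. Choose an
orthonormal basis $\Phi_i$ of each $U_i$, and let $L$ be the matrix with columns $Zf$,
for $f\in\Phi=\Phi_1\cup\cdots\cup\Phi_m$. The new eigenvalues of the above multigraph
are the eigenvalues of $L^\top gMg^\top L$. By Lemma \ref{swaps}, it suffices to prove
that
\begin{equation}\label{goal}
p(x)=\E_{g\in G}\det(xI-L^\top gMg^\top L)>0\qquad(x>\rho_B).
\end{equation}

Let $W_{ij}$ be the space of vectors in $\R^{H_{ij}}$ with zero sum, and
$W=\bigoplus W_{ij}$. This space contains the columns of $L$ and is invariant under
$G$ and $M$. Hence $p$ can be computed inside $W$, where Lemma \ref{quadrature}
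applies. We use that lemma to change both the group and the operator $M$.

Identify $\R^{H_{ij}}$ with $\R^{V_i}\otimes\R^{b_{ij}}$, and let $e_c$ be the
canonical basis vectors of the second factor. The $(n_i-1)b_{ij}$ vectors
$$
f\otimes e_c\qquad(f\in\Phi_i,\ 1\le c\le b_{ij})
$$
are orthonormal and lie in $W_{ij}$. We say that $f\otimes e_c$ is {\it attached} to
$f$. Complete these vectors to an orthonormal basis of $W_{ij}$ by adding $b_{ij}-1$
further vectors, which we call {\it unattached}. The column $Zf$ of $L$ is exactly
the sum of all the basis vectors attached to $f$. So, in this basis, $L$ is again an
incidence matrix between ``half-edges'' and ``vertices''. Now there are $n_i-1$
vertices of type $i$, namely the elements of $\Phi_i$, and some half-edges belong to
no vertex.

For $i\ne j$, the involution $M$ maps $W_{ij}$ isometrically onto $W_{ji}$. After
conjugating by an orthogonal map of $W_{ji}$, it pairs the basis vectors of $W_{ij}$
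with those of $W_{ji}$. For $i=j$, put $|H_{ii}|=2s$. On $W_{ii}$, the operator $M$
has the eigenvalue $1$ with multiplicity $s-1$, and the eigenvalue $-1$ with
multiplicity $s$. It is therefore orthogonally conjugate to an operator that pairs
$2s-2$ of the basis vectors and sends the remaining one to its negative. Call the
resulting operator on $W$ by the name $M'$. By Lemma \ref{quadrature},
$$
p(x)=\E_\pi\,\E_\sigma\det(xI-L^\top\sigma\pi M'\pi^\top\sigma L),
$$
where $\pi$ permutes the basis of each $W_{ij}$ uniformly at random, and $\sigma$ is
diagonal with independent uniform signs.

Fix $\pi$, and define a multigraph on the vertex set $\Phi$ as follows. Each pair of
basis vectors exchanged by $\pi M'\pi^\top$ gives an edge $ff'$ if its members are
attached to $f$ and $f'$, and gives nothing if one of them is unattached. Let
$\delta_f\ge0$ be the number of basis vectors attached to $f$ that $\pi M'\pi^\top$
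sends to their negatives. Then
$$
xI-L^\top\sigma\pi M'\pi^\top\sigma L={\rm diag}(x+\delta_f)-A_\sigma,
$$
where $A_\sigma$ is the adjacency matrix of this multigraph with a sign on each edge.
The signs are independent and uniform, because different edges come from disjoint
pairs of basis vectors.

We now average over the signs, as in the identity of Godsil and Gutman \cite{gg}. In
the expansion of the determinant, a monomial survives only if every edge occurs in it
an even number of times. A loop occurs at most once, and any other edge occurs twice
only in a transposition. Hence the average is $\mu_{\Delta_\pi}(x)$, where
$\Delta_\pi$ is our multigraph with its loops removed. A vertex of type $j$ of
$\Delta_\pi$ sends at most $b_{jk}$ edges to vertices of type $k$. By Lemma
\ref{matching}, $p(x)=\E_\pi\,\mu_{\Delta_\pi}(x)$ is positive for $x>\rho_B$. This is
(\ref{goal}).
\end{proof}

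Taking for $B$ an adjacency matrix, with all the $n_i$ equal, we recover the theorem
on lifts of \cite{hps}. The matrix
$\left(\begin{smallmatrix}0&d\\ d&0\end{smallmatrix}\right)$ gives the bipartite
Ramanujan multigraphs of all sizes of \cite{mss4}.

The loops and parallel edges can be removed at the cost of a bounded factor in the
order. The idea is that $a$ parallel edges can be lifted to a complete bipartite
graph $K_{a,a}$, which contributes nothing to the new eigenvalues.

\begin{theo}\label{simple}
Let $B$ be a degree matrix with largest entry $b$, and let $(n_1,\ldots,n_m)$ be an
admissible size vector. Then there is a simple graph with a regular partition into
cells of sizes $2\,b!\,n_i$, with quotient matrix $B$, whose new eigenvalues are all
at most $\rho_B$.
\end{theo}

\begin{proof}
Call a multigraph {\it optimal} if it has quotient $B$ and its new eigenvalues are at
most $\rho_B$. Let $\G$ be optimal, let $\G_0$ be a loopless spanning sub-multigraph,
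and let $a\ge2$. Apply Theorem \ref{main} to the adjacency matrix of each component of
$\G_0$, with all sizes equal to $a$. We get a multigraph $\G_0'$ on
$V\times\{1,\ldots,a\}$ in which the fibres $\{v\}\times\{1,\ldots,a\}$ form a regular
partition with quotient $A(\G_0)$. It has no loops, and the number of edges between
two of its vertices is at most the corresponding number in $\G_0$. Let $U'$ be the
space of vectors with zero sum on every fibre. By Lemma \ref{basic}(c), the
eigenvalues of $\G_0'$ on $U'$ are at most $\rho_B$.

Suppose that we add edges to $\G_0'$ so that the fibres form a regular partition with
quotient $A(\G)$, and that the added edges act on $U'$ as a negative semidefinite
operator. The resulting multigraph has quotient $B$. Its new eigenvalues are those of
$\G$ together with its eigenvalues on $U'$, so it is again optimal. We use this in two
ways, starting from the multigraph given by Theorem \ref{main}.

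First take $a=2$, and let $\G_0$ be $\G$ without its loops. Join the two vertices of
the fibre over $v$ by $(A)_{vv}$ parallel edges. On $U'$, these edges act as a
diagonal matrix with entries $-(A)_{vv}\le0$. We obtain an optimal multigraph without
loops. Since it has quotient $B$, its edge multiplicities are at most $b$.

Next suppose that $\G$ is optimal and loopless, with multiplicities at most $a$, where
$a\ge2$. Obtain $\G_0$ by deleting all the edges of multiplicity exactly $a$. For each
pair of vertices joined by such edges, put a complete bipartite graph between their
fibres. These edges act as zero on $U'$. We obtain an optimal loopless multigraph with
multiplicities at most $a-1$. Doing this for $a=b,b-1,\ldots,2$ ends with a simple
graph, and the sizes have been multiplied by $2\,b!$ in all.
\end{proof}

Let $k$ be the number of eigenvalues of $B$ that are at least $\rho_B$. Mohar
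\cite{mo10} calls a graph with quotient $B$ a {\it $B$-Ramanujan graph} if
$\lambda_{k+1}\le\rho_B$, and he conjectured that infinitely many exist for every $B$.
By the lifting theorem of \cite{mss1}, one example yields infinitely many, so the
difficulty lies in finding the first. Since multiples of admissible size vectors are
admissible, Theorem \ref{simple} gives the following.

\begin{coro}
For every degree matrix $B$ there are infinitely many $B$-Ramanujan graphs. If
$\rho_B<\lambda_1(B)$, they can be taken to be connected.
\end{coro}

\section{The trees that cover Ramanujan graphs}

Let $\T$ be the universal cover of some connected graph. Does $\T$ cover a Ramanujan
graph? The answer is yes for regular and biregular trees \cite{mss1}, whereas Lubotzky
and Nagnibeda \cite{ln98} found trees for which it is no. We can now answer the
question for every $\T$.

The automorphism group of $\T$ has finitely many orbits on the vertices. Let $b_{ij}$
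be the number of neighbours in the $j$-th orbit of a vertex in the $i$-th orbit, and
call $B=(b_{ij})$ the {\it orbit matrix} of $\T$. If $\T$ is the universal cover of
$\G$, the covering transformations are automorphisms of $\T$ and act transitively on
each fibre. So the orbits induce a regular partition of $\G$ with quotient $B$. In
particular, $B$ is a degree matrix and $\T=\T_B$.

\begin{theo}\label{trees}
Let $\T$ be the universal cover of a connected graph, with orbit matrix $B$. Then $\T$
covers a Ramanujan graph if and only if every eigenvalue $\theta\ne\pm\lambda_1(B)$ of
$B$ satisfies $|\theta|\le\rho_B$. If this holds and $\T$ is infinite, then $\T$ covers
infinitely many bipartite Ramanujan graphs.
\end{theo}

\begin{proof}
Every connected graph covered by $\T$ inherits the eigenvalues of $B$ and has largest
eigenvalue $\lambda_1(B)$. So the condition is necessary. If $\lambda_1(B)\le\rho_B$,
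every such graph is Ramanujan. When $\T$ is infinite, these graphs contain a cycle, and
hence have arbitrarily large connected bipartite covers.

Assume now that $\lambda_1(B)>\rho_B$ and that the condition holds. Put $B'=B$ if $B$
is bipartite, and $B'=\left(\begin{smallmatrix}0&B\\ B&0\end{smallmatrix}\right)$
otherwise. Then $B'$ is a bipartite degree matrix whose tree is $\T$, and its
eigenvalues are, up to sign, those of $B$. Theorem \ref{simple} gives arbitrarily large
graphs with quotient $B'$ and new eigenvalues at most $\rho_B$. By Lemma \ref{basic},
they are connected and bipartite, and their new eigenvalues lie in $[-\rho_B,\rho_B]$.
Thus they are Ramanujan.
\end{proof}

\begin{example}
The matrix $\left(\begin{smallmatrix}2&3\\ 5&4\end{smallmatrix}\right)$ has eigenvalues
$7$ and $-1$. Its tree contains the $5$-regular tree, so $\rho_B\ge4$, and it covers
infinitely many Ramanujan graphs. On the other hand,
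$\left(\begin{smallmatrix}0&9\\ 9&1\end{smallmatrix}\right)$ has the eigenvalue
$(1-\sqrt{325})/2<-8$. Its tree has maximum degree $10$, so $\rho_B\le6$, and it covers
no Ramanujan graph.
\end{example}

\section{The diameter and the $k$-independence number}

The results of Section 4 reduce the search for extremal graphs to the choice of a small
matrix. In the rest of the paper $d\ge3$, and the quotient is a path of cells that grow
towards the middle. Given $R\ge1$ and integers $1\le c_1,\ldots,c_R<d$, put $c_0=0$.
Define $B(c_1,\ldots,c_R)$ on the indices $0,\ldots,R$ and $0',\ldots,R'$ by
$$
b_{j,j-1}=c_j\ \ (1\le j\le R),\qquad b_{j,j+1}=d-c_j\ \ (0\le j<R),\qquad
b_{R,R'}=d-c_R,
$$
together with the same rules with primed and unprimed indices interchanged, all other
entries being zero. This is a bipartite degree matrix, and its tree is $d$-regular. Its
size vectors satisfy $n_{j'}=n_j$ and $n_{j+1}/n_j=(d-c_j)/c_{j+1}$. Put
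$a_j=\sqrt{(d-c_j)c_{j+1}}$ for $0\le j<R$.

\begin{lema}\label{path}
Suppose that there are positive numbers $f_0,\ldots,f_R$ such that
\begin{equation}\label{super}
a_{j-1}f_{j-1}+a_jf_{j+1}\le\lambda f_j\qquad(0\le j\le R),
\end{equation}
where undefined terms are omitted. Then the second largest eigenvalue of
$B(c_1,\ldots,c_R)$ is at most $\lambda$. In particular, if $c_1=\cdots=c_R=c<d/2$, it
is at most $2\sqrt{c(d-c)}$.
\end{lema}

\begin{proof}
Let $J$ be the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries
$a_0,\ldots,a_{R-1}$. By (\ref{super}), its largest eigenvalue is at most $\lambda$.
Deleting the index $R'$ from the symmetric form of $B(c_1,\ldots,c_R)$ leaves the direct
sum of $J$ and a principal submatrix of $J$. The first statement now follows from
interlacing.

For the second, put $a=\sqrt{c(d-c)}$. Then $a_j=a$ for $j\ge1$, and $a_0^2=cd\le2a^2$.
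So (\ref{super}) holds with $\lambda=2a$, $f_0=a_0/(2a)$, and $f_j=1$ for $j\ge1$.
\end{proof}

We compare our graphs with the standard bounds given by Chebyshev polynomials, due to
Lubotzky, Phillips and Sarnak \cite{lps}, Chung, Faber and Manteuffel \cite{cfm}, and
Van Dam and Haemers \cite{vdh}. These were refined by means of the alternating
polynomials in \cite{fgy,f99}. We need their bipartite form, and recall its short proof.

\begin{lema}\label{upper}
Let $1\le c<d/2$ and $r=(d-c)/c$. Let $\G$ be a connected bipartite $d$-regular graph on
$n$ vertices with $\lambda_2\le\lambda=2\sqrt{c(d-c)}$.
\begin{itemize}
\item[(a)] If $X$ and $Y$ are sets of $w\ge1$ vertices, each contained in a colour class,
then $\partial(X,Y)<2\log_r(n/w)+2$.
\item[(b)] For every $R\ge1$, we have $\alpha_{2R}<2+4n/r^R$.
\end{itemize}
\end{lema}

\begin{proof}
Let $T_k$ be the Chebyshev polynomial of degree $k$, let $P=T_k(A/\lambda)$, and put
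$\tau=T_k(d/\lambda)=\frac12(r^{k/2}+r^{-k/2})$. Separating the eigenvalues $\pm d$, we
get a matrix $P'$ of norm at most $1$ such that $(P)_{uv}=2\tau/n+(P')_{uv}$ whenever
$\partial(u,v)\equiv k\pmod2$. Also, $(P)_{uv}=0$ whenever $\partial(u,v)>k$.

In (a) we may assume that $k=\partial(X,Y)-2\ge0$. Then
$0=\one_X^\top P\one_Y\ge2\tau w^2/n-w$, so that $r^{k/2}<2\tau\le n/w$.

In (b), take $k=2R$, and let $X$ be a set of $w\ge1$ vertices of one colour class at mutual
distance greater than $k$. Then
$2\tau w^2/n-w\le\one_X^\top P\one_X\le w(2\tau/n+1)$. Hence $w\le1+n/\tau<1+2n/r^R$, and
we add the contributions of the two classes.
\end{proof}

\subsection{Ramanujan graphs}

In a Ramanujan graph, almost all distances are $(1+o(1))\log_{d-1}n$ \cite{lp,sa}, while
Lemma \ref{upper} with $c=w=1$ allows a diameter twice as large. The largest diameters
previously known to us for an infinite family are those of Sardari \cite{sa}, who obtained
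the factor $4/3$ for certain graphs from \cite{lps}. The true extremal factor is $2$.

\begin{theo}\label{codes}
For all $d\ge3$, $R\ge2$ and $t\ge1$, there is a simple bipartite $d$-regular Ramanujan
graph on
$$
n=2t\cdot\frac{d(d-1)^R-2}{d-2}
$$
vertices that has $2t$ vertices at mutual distance at least $2R+1$.
\end{theo}

\begin{proof}
Put $q=d-1$ and start from $B(1,\ldots,1)$. To keep the order as small as possible, we
avoid Theorem \ref{simple} by refining this matrix. Replace the index $R$ by $q$ indices
$R_1,\ldots,R_q$, and $R'$ by $R'_1,\ldots,R'_q$. Put the entry $1$, in both directions,
between $R-1$ and each $R_s$, between $(R-1)'$ and each $R'_s$, and between each $R_s$ and
each $R'_{s'}$. The resulting matrix $B$ is a bipartite degree matrix with row sums $d$.
It has the admissible size vector
$$
n_0=t,\qquad n_j=tdq^{j-1}\ \ (1\le j<R),\qquad n_{R_s}=tdq^{R-2},
$$
with the same values for the primed indices. These sizes add up to the stated $n$.

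On the vectors that are constant on the $R_s$ and on the $R'_s$, the matrix $B$ acts as
$B(1,\ldots,1)$. It annihilates the vectors with zero sum that are supported on the $R_s$,
or on the $R'_s$. By Lemma \ref{path} and the symmetry of the spectrum, the eigenvalues
of $B$ are $\pm d$, each simple, and others of absolute value at most $2\sqrt q=\rho_B$.
Theorem \ref{main} and Lemma \ref{basic} now give a connected bipartite multigraph whose
eigenvalues other than $\pm d$ all have absolute value at most $2\sqrt q$. It is simple,
because $B$ has zero diagonal and $\min\{b_{ij},b_{ji}\}\le1$ for all $i,j$.

Each vertex outside $V_0\cup V_{0'}$ has exactly one neighbour in the preceding layer.
So, after deleting the edges between primed and unprimed cells, we are left with $2t$
disjoint trees of depth $R$, rooted at the vertices of $V_0\cup V_{0'}$. The deleted edges
only join vertices of depth $R$. Therefore the roots are at mutual distance at least
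$2R+1$.
\end{proof}

\begin{coro}\label{diameter}
For every $d\ge3$ there are infinitely many bipartite $d$-regular Ramanujan graphs whose
order $n$ and diameter $D$ satisfy
$$
D>2\log_{d-1}n+1-2\log_{d-1}\frac{2d}{d-2}>2\log_{d-1}n-5.
$$
Every bipartite $d$-regular Ramanujan graph satisfies $D<2\log_{d-1}n+2$.
\end{coro}

\begin{proof}
With $t=1$, Theorem \ref{codes} gives $D\ge2R+1$ and $n<\frac{2d}{d-2}(d-1)^R$. The
quantity $2\log_{d-1}\frac{2d}{d-2}$ decreases with $d$, and is less than $6$ for $d=3$.
The upper bound is Lemma \ref{upper}(a).
\end{proof}

For $d\ge9$ we have $\big(\frac{2d}{d-2}\big)^2\le d-1$. In this case, no bipartite
$d$-regular Ramanujan graph of the same order has diameter greater than $2R+2$, so our
graphs are within one of the maximum. For general $t$, the roots in Theorem \ref{codes}
form a perfect code of radius $R$, and
$$
\alpha_{2R}>\frac{d-2}{d}\cdot\frac{n}{(d-1)^R}.
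$$
Thus the spectral bound for the $k$-independence number in Lemma \ref{upper}(b) is sharp
up to an absolute constant factor, for all $d$, $R$ and $t$.

\subsection{Larger second eigenvalues}

The same construction shows that the dependence on $\lambda_2$ in Lemma \ref{upper}(a) is
also correct.

\begin{theo}
Let $1\le c<d/2$, $r=(d-c)/c$, and $R\ge1$. There are arbitrarily large connected
bipartite $d$-regular graphs with $\lambda_2\le2\sqrt{c(d-c)}$ that contain two sets $X,Y$
of the same size $w$, each inside a colour class, such that
$$
\partial(X,Y)\ge2R+1>2\log_r\frac nw+1-2\log_r\frac{2d}{d-2c}.
$$
\end{theo}

\begin{proof}
Apply Theorem \ref{simple} to $B(c,\ldots,c)$, and take $X=V_0$ and $Y=V_{0'}$. The bound
on $\lambda_2$ follows from Lemma \ref{path}, since $d-1\le c(d-c)$. The graph is connected
and bipartite by Lemma \ref{basic}. Finally,
$$
\frac nw=2\Big(1+\frac dc\sum_{j=0}^{R-1}r^j\Big)<\frac{2d}{d-2c}\,r^R.\qedhere
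$$
\end{proof}

When $c$ divides $d$ we can start from $n_0=1$, so that $w=2\,d!$. For these values of $c$,
the bound for the diameter is therefore attained up to an additive constant depending only
on $d$.

\section{The vertex expansion}

Let $N(X)$ be the set of neighbours of a vertex set $X$. Kahale \cite{ka} proved that, in a
$d$-regular Ramanujan graph, $|N(X)|\ge(d/2-o(1))|X|$ as $|X|/n\to0$. He also showed that
the factor $d/2$ cannot be improved if the eigenvalue bound is relaxed to
$2\sqrt{d-1}+o(1)$, and McKenzie and Mohanty \cite{mm} gave such examples with large girth.
Kamber and Kaufman \cite{kk} found sets of size $O(\sqrt n)$ with expansion $d/2$ in certain
arithmetic Ramanujan graphs, where $d-1$ is a prime power. We obtain Ramanujan examples of
every degree, with sets of linear size.

\begin{theo}
For every $d\ge3$ and $\varepsilon>0$ there are a number $0<\eta<\varepsilon$ and arbitrarily
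large bipartite $d$-regular Ramanujan graphs with a set $X$ of $\eta n$ vertices such that
every vertex of $N(X)$ has exactly two neighbours in $X$. In particular,
$|N(X)|=\frac d2|X|$.
\end{theo}

\begin{proof}
Consider $B(2,1,\ldots,1)$ with $R\ge2$. Here $a_0=\sqrt{2d}$, $a_1=\sqrt{d-2}$, and
$a_j=\sqrt{d-1}$ for $j\ge2$. Take $\lambda=2\sqrt{d-1}$ and
$$
f_0=\tfrac12\sqrt{2d},\qquad f_1=\sqrt{d-1},\qquad f_j=\sqrt{d-2}\ \ (2\le j\le R).
$$
Then (\ref{super}) holds, with equality for $j<R$. By Lemma \ref{path}, Theorem \ref{simple}
and Lemma \ref{basic}, there are arbitrarily large bipartite Ramanujan graphs with this
quotient. The set $X=V_0$ has $N(X)=V_1$, and each vertex of $V_1$ has two neighbours in $X$.
The ratio $\eta=|X|/n$ depends only on $d$ and $R$, and tends to $0$ as $R$ grows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{cfm}
F.R.K. Chung, V. Faber, and T.A. Manteuffel, An upper bound on the diameter of a graph from
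eigenvalues associated with its Laplacian, {\it SIAM J. Discrete Math.} {\bf 7} (1994),
443--457.

\bibitem{vdh}
E.R. van Dam and W.H. Haemers, Eigenvalues and the diameter of graphs, {\it Linear and
Multilinear Algebra} {\bf 39} (1995), 33--44.

\bibitem{f99}
M.A. Fiol, Eigenvalue interlacing and weight parameters of graphs, {\it Linear Algebra Appl.}
{\bf 290} (1999), 275--301.

\bibitem{fgy}
M.A. Fiol, E. Garriga, and J.L.A. Yebra, On a class of polynomials and its relation with the
spectra and diameters of graphs, {\it J. Combin. Theory Ser. B} {\bf 67} (1996), 48--61.

\bibitem{fh}
W. Fulton and J. Harris, ``Representation Theory: A First Course,'' Springer-Verlag, New York,
1991.

\bibitem{go81}
C.D. Godsil, Matchings and walks in graphs, {\it J. Graph Theory} {\bf 5} (1981), 285--297.

\bibitem{gg}
C.D. Godsil and I. Gutman, On the matching polynomial of a graph, {\it in} ``Algebraic Methods
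in Graph Theory,'' Vol. I, North-Holland, Amsterdam, 1981, 241--249.

\bibitem{gr95}
Y. Greenberg, ``On the Spectrum of Graphs and Their Universal Covering,'' Ph.D. Thesis, Hebrew
University of Jerusalem, 1995.

\bibitem{gm}
A. Gribinski and A.W. Marcus, Existence and polynomial time construction of biregular,
bipartite Ramanujan graphs of all degrees, preprint, 2021.

\bibitem{ha95}
W.H. Haemers, Interlacing eigenvalues and graphs, {\it Linear Algebra Appl.} {\bf 226--228}
(1995), 593--616.

\bibitem{hps}
C. Hall, D. Puder, and W.F. Sawin, Ramanujan coverings of graphs, {\it Adv. Math.} {\bf 323}
(2018), 367--410.

\bibitem{hl}
O.J. Heilmann and E.H. Lieb, Theory of monomer-dimer systems, {\it Comm. Math. Phys.} {\bf 25}
(1972), 190--232.

\bibitem{ka}
N. Kahale, Eigenvalues and expansion of regular graphs, {\it J. ACM} {\bf 42} (1995),
1091--1106.

\bibitem{kk}
A. Kamber and T. Kaufman, Combinatorics via closed orbits: number theoretic Ramanujan graphs are
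not unique neighbor expanders, {\it in} ``Proc. 54th ACM Symposium on Theory of Computing,''
2022.

\bibitem{lp}
E. Lubetzky and Y. Peres, Cutoff on all Ramanujan graphs, {\it Geom. Funct. Anal.} {\bf 26}
(2016), 1190--1216.

\bibitem{ln98}
A. Lubotzky and T. Nagnibeda, Not every uniform tree covers Ramanujan graphs, {\it J. Combin.
Theory Ser. B} {\bf 74} (1998), 202--212.

\bibitem{lps}
A. Lubotzky, R. Phillips, and P. Sarnak, Ramanujan graphs, {\it Combinatorica} {\bf 8} (1988),
261--277.

\bibitem{mss1}
A.W. Marcus, D.A. Spielman, and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs
of all degrees, {\it Ann. of Math.} {\bf 182} (2015), 307--325.

\bibitem{mss4}
A.W. Marcus, D.A. Spielman, and N. Srivastava, Interlacing families IV: Bipartite Ramanujan
graphs of all sizes, {\it SIAM J. Comput.} {\bf 47} (2018), 2488--2509.

\bibitem{mm}
T. McKenzie and S. Mohanty, High-girth near-Ramanujan graphs with lossy vertex expansion,
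{\it in} ``Proc. 48th International Colloquium on Automata, Languages, and Programming,'' 2021.

\bibitem{mo10}
B. Mohar, A strengthening and a multipartite generalization of the Alon--Boppana--Serre theorem,
{\it Proc. Amer. Math. Soc.} {\bf 138} (2010), 3899--3909.

\bibitem{sa}
N.T. Sardari, Diameter of Ramanujan graphs and random Cayley graphs, {\it Combinatorica} {\bf 39}
(2019), 427--446.

\end{thebibliography}
\end{document}
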